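\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}\def\KK{{\mathbb K}}
\def\cO{{\mathcal O}}\def\cH{{\mathcal H}}\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}
\def\cF{{\mathcal F}}\def\cZ{{\mathcal Z}}\def\cG{{\mathcal G}}
\def\fs{{\mathfrak s}}\def\fp{{\mathfrak p}}\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}\def\ft{{\mathfrak t}}\def\fa{{\mathfrak a}}
\def\Irr{{\rm Irr}}\def\End{{\rm End}}\def\Hom{{\rm Hom}}
\def\Ind{{\rm Ind}}\def\Conj{{\rm Conj}}\def\Aut{{\rm Aut}}
\def\Gr{{\rm Gr}}\def\Tr{{\rm Tr}}\def\reg{{\rm reg}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\SO{{\rm SO}}\def\PGL{{\rm PGL}}
\def\q{/\!/}
\begin{document}
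\title{The Hecke algebra of a reductive $p$-adic group:
the geometric conjecture and its limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aubert, Baum and Plymen conjectured that each Bernstein ideal in the Hecke
algebra of a reductive $p$-adic group $G$ is geometrically equivalent to the
coordinate ring of an extended quotient. We prove the twisted crossed product
form of the conjecture for every $G$ and every ideal. We prove the original,
commutative form for the Iwahori ideal of every $G$, and for all ideals of
$\SL(n)$ and of the symplectic and special orthogonal groups. We show that the
commutative form is false for a certain split group, in a case where no
twisting occurs.
\end{abstract}

\section{Introduction}

The smooth representations of a connected reductive group $G$ over a
nonarchimedean local field $F$ are the nondegenerate modules over one algebra,
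the convolution algebra $\cH(G)$ of locally constant functions with compact
support. Bernstein \cite{B} split this algebra into ideals:
\[\cH(G)=\bigoplus_{\fs}\cH^\fs(G).\]
To an inertial class $\fs=[L,\sigma]_G$ he attached the complex torus $D$ of
unramified twists of $\sigma$, and a finite group $W_\fs$ acting on $D$. The
centre of the corresponding category of modules is $k=\cO(D/W_\fs)$.

The \emph{extended quotient} is the affine variety
\[D\q W_\fs=\{(w,x)\in W_\fs\times D: wx=x\}/W_\fs.\]
Aubert, Baum and Plymen \cite{ABP} introduced a relation $\asymp$ between
$k$-algebras, called \emph{geometric equivalence}, and conjectured that
\begin{enumerate}
\item[(1)] $\cH^\fs(G)\asymp\cO(D\q W_\fs)$;
\item[(2)] the resulting bijection takes the tempered representations onto the
part of $D\q W_\fs$ that lies over the unitary points of $D$.
\end{enumerate}
They proved this for $W_\fs=1$, for $\SL(2)$ and for $\GL(n)$, and they proved
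(1) for the Iwahori ideals of $\PGL(n)$ and $\SO(5)$. The principal series of
$G_2$ is treated in \cite{ABP2}.

Later work, joint with Solleveld, compares $\cH^\fs(G)$ with a crossed product.
Lusztig's asymptotic algebra gives such an equivalence for affine Hecke
algebras with equal parameters \cite{BN,ABPS3}, and for the inner forms of
$\GL(n)$ and $\SL(n)$ \cite{ABPS2}. For the inner forms of $\SL(n)$ the crossed
product has to be twisted by a $2$-cocycle. For split groups the commutative
form was retained, see the appendix to \cite{ABPS1}. For arbitrary $G$,
Solleveld constructed a twisted crossed product $A_\fs$ and a bijection between
the simple modules of $\cH^\fs(G)$ and of $A_\fs$ \cite{So1}, and he compared
their Hochschild homology \cite{So2}. To our knowledge, an equivalence of the
algebras themselves has not been obtained in this generality.

In section 2 we recall geometric equivalence. In section 3 we give a criterion
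for it which involves only the multiplicities of simple modules.

In section 4 we replace $\cH^\fs(G)$ by a version of the asymptotic algebra of
Braverman and Kazhdan \cite{BK}, and we deform its central character.

In section 5 we prove, for all $G$ and all $\fs$, that
\[\cH^\fs(G)\asymp A_\fs,\]
with the analogue of (2). This is Theorem~\ref{main}. Its proof uses
Solleveld's results on representations, which we state there.

In section 6 we give a condition under which a crossed product is equivalent to
the coordinate ring of the extended quotient.

In section 7 we prove (1) and (2) for the Iwahori ideal of every $G$, and for
every ideal of $\SL(n)$ and of the symplectic and special orthogonal groups.
This is Theorem~\ref{cases}.

In section 8 we disprove (1) for a split subgroup of
${\rm GSpin}(8)\times\GL(2)\times\GL(2)$. This is Theorem~\ref{counter}. The
cocycle in this example is trivial.

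In section 9 we record some consequences, and what is left open.

\section{Geometric equivalence}

Let $k=\cO(X)$, with $X$ a complex affine variety. A $k$-algebra is of
\emph{finite type} if it is finitely generated as a $k$-module. The relation
$\asymp$ of \cite[\S5]{ABP} is generated by three moves.

\textsc{Morita equivalence} of $k$-algebras with local units.

\textsc{Morphisms which preserve the spectrum with respect to filtrations}.
These are morphisms $\phi:A\to B$ of finite type algebras, with finite
filtrations by ideals $I_j$, $J_j$ such that $\phi(I_j)\subset J_j$, and such
that each $I_j/I_{j-1}\to J_j/J_{j-1}$ is spectrum preserving. The latter means
that the preimage of a primitive ideal lies in a unique primitive ideal, and
that this defines a bijection of primitive ideal spaces.

\textsc{Deformation of the central character}. Let $A$ be unital, and let a
homomorphism from $k$ to the centre of $A[t,t^{-1}]$ be given. If its
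specializations at all $t\in\CC^\times$ make $A$ of finite type, then the
resulting $k$-algebras are equivalent.

Until section 8, algebras other than $\cH^\fs(G)$ and its ideals are unital and
of finite type, and homomorphisms are unital and $k$-linear. For a prime
$\fp\subset k$ with residue field $\kappa$, let $S_\fp(A)$ be the finite set of
simple $A\otimes_k\bar\kappa$-modules. The Galois group of $\kappa$ acts on it.
For a closed point $x$ we write $S_x(A)$. Restriction along a homomorphism
$A\to B$ gives nonnegative, Galois equivariant \emph{multiplicity matrices}
\[m_\fp:\QQ[S_\fp(B)]\to\QQ[S_\fp(A)].\]
So does the tensor product with an $A$-$B$-bimodule which is finitely generated
and projective over $B$. We use two standard facts, cf.\ \cite{KNS}.

\emph{Spreading out.} Over a dense open subset of $V(\fp)$, the algebra
$A/\fp A$ is a nilpotent extension of an Azumaya algebra over a finite \'etale
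cover. The fibres of this cover are the sets $S_x(A)$, and its generic fibre is
$S_\fp(A)$. On a smaller dense open subset we have $m_x=m_\fp$.

\emph{Lying over.} If $A\subset B$, every simple $A$-module is a composition
factor of a simple $B$-module. (Lift an idempotent to the completion at $x$.)

\begin{defn}
A matrix $f:\QQ[S']\to\QQ[S]$ is \emph{triangular} if there are a bijection
$\beta:S'\to S$ and a partial order on $S$ such that each $f(s)$ is a positive
multiple of $\beta(s)$ plus a combination of smaller elements. A homomorphism is
\emph{triangular} if $m_x$ is triangular for all $x\in X$.
\end{defn}

The matrix $f$ determines $\beta$ and the weakest such order. So both are
invariant under any group for which $f$ is equivariant.

\begin{lem}\label{tri}
A triangular homomorphism $\phi:A\to B$ preserves the spectrum with respect to
filtrations.
\end{lem}
\begin{proof}
By spreading out, filter $X$ by closed subsets with connected differences, over
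which the simple modules form \'etale covers and $m_x$ is locally constant. Over
each stratum, $\beta$ and the order are invariant under monodromy. So $\beta$
matches the components of the two covers, and the order induces a partial order
on these components. Remove the components from $\Irr(B)$ one at a time,
starting with the open stratum, and within each stratum with the largest
component. We obtain closed sets $\Irr(B)=F_0\supset F_1\supset\cdots$, and the
composition factors of the members of $F_j$ make up $\beta(F_j)$.

Let $J_j$ be the annihilator of $F_j$ and $I_j=\phi^{-1}(J_j)$. By lying over,
$\Irr(A/I_j)=\beta(F_j)$. A member $\pi$ of $F_{j-1}\setminus F_j$ has, up to
isomorphism, just one composition factor not killed by $I_j$, namely
$\beta(\pi)$. Hence $I_j/I_{j-1}\to J_j/J_{j-1}$ is spectrum preserving. The
ideals $I_0$, $J_0$ are nilpotent and have empty spectra.
\end{proof}

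We write $A\approx B$ if $A$ and $B$ are joined by a chain of triangular
homomorphisms and Morita equivalences. Then $A\asymp B$, and the resulting
bijection preserves central characters.

\section{A criterion}

In this section a group acts on the finite sets $S$, $S'$, and all matrices are
rational and equivariant. Inequalities hold entry by entry.

\begin{defn}\label{adm}
An invertible matrix $m:\QQ[S']\to\QQ[S]$ is \emph{admissible} if, after an
equivariant identification $S'=S$, there are invertible matrices
$1=p_0,p_1,\dots,p_l=m$ such that $p_i\ge0$, $p_i^{-1}m\ge0$, and for each $i$
one of $p_i^{-1}p_{i+1}$, $p_{i+1}^{-1}p_i$ is nonnegative and triangular.
\end{defn}

Nonnegative triangular matrices are admissible, and so are products of
admissible matrices. Admissibility passes to subgroups.

\begin{lem}\label{jets}
Let a finite group $\Gamma$ act on an affine variety $Y$ and on a matrix algebra
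$\End V$. For each subgroup $H$ let $E_H\subset(\End V)^H$ be a unital
subalgebra, with $g(E_H)=E_{gHg^{-1}}$ and $E_H\subset E_{H'}$ for
$H'\subset H$. Let $n\ge1$, and let $C$ consist of the
$f\in(\cO(Y)\otimes\End V)^\Gamma$ such that
\[f\bmod\fm_y^n\ \in\ \cO(Y)/\fm_y^n\otimes E_{\Gamma_y}
\qquad\text{for all }y\in Y.\]
Then evaluation at $y$ maps $C$ onto $E_{\Gamma_y}$, and it identifies the
simple $C$-modules over $\Gamma y$ with the simple $E_{\Gamma_y}$-modules.
\end{lem}
\begin{proof}
Put $H=\Gamma_y$. Choose an $H$-invariant function $\varphi$ with $\varphi(y)=1$
which vanishes to order $n$ along $Y^g$ and at $gy$, for all $g\notin H$. For
$e\in E_H$ put $f=\sum_{g\in\Gamma/H}g(\varphi\otimes e)$. At any point $z$, the
term $g(\varphi\otimes e)$ vanishes to order $n$ unless
$\Gamma_z\subset gHg^{-1}$, in which case $g(e)\in E_{\Gamma_z}$. So $f\in C$
and $f(y)=e$. Now apply lying over to $C\subset\cO(Y)\otimes\End V$.
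\end{proof}

\begin{prop}\label{crit}
Let a finite group $W$ act on a torus $T$, let $k=\cO(T)^W$, and let
$A=\cO(T)\rtimes\CC[W,\natural]$ be a twisted crossed product. If $\phi:A\to B$
is a homomorphism such that every $m_\fp$ is admissible, then $A\approx B$.
\end{prop}
\begin{proof}
\emph{Step 1.} We have $A=(\cO(T)\otimes\End V)^W$ with $V=\CC[W,\natural]$. Let
$\cO(T)$ be generated by $n$ elements as a $k$-module, and let $A'\subset A$ be
the algebra of Lemma~\ref{jets} for this $n$ and $E_H=(\End V)^H$. The inclusion
has $m_x=1$ for all $x$. Let $x\in T$ lie over the maximal ideal $\fn\subset k$,
and let $a\in A'$ vanish at $x$. The coefficients of $a\bmod\fm_x^n$ are
$W_x$-invariant and vanish at $x$, so they come from $\fn$. Also
$\fm_x^n\subset\fn\cO(T)$ locally at $x$. Hence $a\in\fn A$, and the image of
$A'$ in $A/\fn A$ is semisimple.

Since the $m_x$ are invertible, $A'\to\phi(A')$ is triangular. We now rename
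$\phi(A')$ as $A$. Thus $A\subset B$, and $A$ acts semisimply on every simple
$B$-module. By spreading out, for every $\fp$ the image $\bar A$ of
$A\otimes\kappa$ in $\bar B=(B\otimes\kappa)/{\rm rad}$ is semisimple.

\emph{Step 2.} Fix $\fp$. We claim that for some $r$ there is a chain of
semisimple $\kappa$-subalgebras of $M_r(\bar B)$, running from $\bar A$ to
$M_r(\bar B)$ and all containing $\bar A$, in which neighbours are related by an
inclusion with triangular matrix.

A bimodule over two semisimple $\kappa$-algebras is determined by its
multiplicity matrix. Every sufficiently divisible multiple of a nonnegative
equivariant matrix occurs in this way. Let $Z$ be the centre of $\bar A$ and
take the $p_i$ of Definition~\ref{adm}. Choose $\bar A$-$Z$-bimodules $P_i$ and
$Z$-$\bar B$-bimodules $Q_i$ with matrices $\alpha_ip_i$ and
$(r/\alpha_i)p_i^{-1}m_\fp$. Here $r$ and the $\alpha_i$ are large powers of one
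highly divisible integer. The exponent of $\alpha_{i+1}$ is one more than that
of $\alpha_i$ if $p_i^{-1}p_{i+1}$ is nonnegative and triangular, and one less
otherwise. In the first case there is a $Z$-bimodule $U$, with triangular
matrix, such that $P_{i+1}\cong P_i\otimes U$ and $Q_i\cong U\otimes Q_{i+1}$.
The second case is symmetric. Choose the isomorphisms
$P_i\otimes_ZQ_i\cong\bar B^r$ successively, so that they are compatible with
these. Then the algebras $\End_Z(P_i)\subset M_r(\bar B)$, preceded by $\bar A$
and followed by $M_r(\bar B)$, form the required chain.

\emph{Step 3.} For a radical ideal $I\subset k$ put $B[I]=A+IB$. Off $V(I)$ this
algebra agrees with $B$. Since $(IB)^2\subset I\cdot B[I]$, its simple modules
over $V(I)$ come from $A$, and by lying over all simple $A$-modules there occur.
We prove $B[I]\approx B$ by Noetherian induction on $V(I)$. The case $I=0$ is
the proposition.

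Let $\fp$ be a minimal prime over $I$. The homomorphisms
$B[I]\to M_r(B[I])\leftarrow M_r(B)[I]$ are triangular for every $I$, so we may
assume that $r=1$ in Step 2. Let $C_i\subset B$ be the preimages of the members
of the chain. Their simple modules at $\fp$ are those of these members. Choose a
radical ideal $I'\supset I$ such that $V(I)\setminus V(I')$ is a dense open
subset of $V(\fp)$, on which spreading out holds for $A$, the $C_i$ and their
inclusions. Put
\[B_i=A+IB+I'C_i.\]
This algebra agrees with $B$ off $V(I)$, and with $C_i$ on
$V(I)\setminus V(I')$. The square of its ideal $IB+I'C_i$ lies in $I'B_i$, so
over $V(I')$ its simple modules are those of $A$. Therefore the inclusion of
$B[I]$ in the first $B_i$ is triangular, and so are the inclusions between
neighbours. The last $B_i$ is $B[I']$, to which the induction hypothesis
applies.
\end{proof}

\section{The asymptotic algebra of a Bernstein ideal}

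Let a finite group $\Gamma$ act faithfully on a smooth affine variety $Y$. A
\emph{$\Gamma$-bundle} is a vector bundle with a projective action of $\Gamma$,
for a fixed $\CC^\times$-valued cocycle. We say that a $\Gamma$-bundle $\cE$ is
of \emph{Knapp--Stein type} if, for each $y$, we have
$\Gamma_y=\Gamma_y^\circ\rtimes R_y$, where
\begin{itemize}
\item $\Gamma_y^\circ$ acts on the tangent space as a Weyl group, and on the
fibre $\cE_y$ by scalars;
\item $R_y$ preserves a chamber, and every irreducible projective representation
$\rho$ of $R_y$ with the given cocycle occurs in $\cE_y$.
\end{itemize}

\begin{lem}\label{KS}
Let $\cE$ be of Knapp--Stein type and $B=\End(\cE)^\Gamma$. The simple
$B$-modules over $\Gamma y$ are the $\pi_{y,\rho}=\Hom_{R_y}(\rho,\cE_y)$. Let
$\cN$ be a $\Gamma$-bundle with a commuting $\cO(Y)$-linear action of an algebra
$A$. Then $\cP=\Hom(\cE,\cN)^\Gamma$ is a projective right $B$-module, and the
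$A$-modules
\[\cP\otimes_B\pi_{y,\rho}\qquad\text{and}\qquad\Hom_{R_y}(\rho,\cN_y)\]
have the same composition factors.
\end{lem}
\begin{proof}
Complete at $y$, and rescale the operators so that $\Gamma_y^\circ$ acts
trivially on $\cE_y$. Let $\cO^\circ$ be the ring of $\Gamma_y^\circ$-invariants
in $\hat\cO_y$, with maximal ideal $\fn$. We have
$\hat\cE\cong\hat\cO_y\otimes\cE_y$, so $\hat B$ is the endomorphism ring of the
progenerator $\cO^\circ\otimes\cE_y$ of the twisted crossed product
$\cO^\circ\rtimes R_y$. This gives the simple modules. By Chevalley's theorem
$\hat\cN^{\Gamma_y^\circ}$ is free over $\cO^\circ$, hence projective over
$\cO^\circ\rtimes R_y$. So $\cP$ is projective, and
\[\cP\otimes_B\pi_{y,\rho}
=\Hom_{R_y}\big(\rho,(\hat\cN/\fn\hat\cN)^{\Gamma_y^\circ}\big).\]
The graded module associated with $\hat\cN/\fn\hat\cN$ is the tensor product of
$\cN_y$ with the coinvariant algebra. The group $R_y$ fixes a regular point, and
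deformation to its orbit shows that the coinvariant algebra is
$\Ind_{R_y}^{\Gamma_y}1$ as a $\Gamma_y$-module. Now apply Frobenius
reciprocity.
\end{proof}

Fix $\fs=[L,\sigma]_G$ with $\sigma$ unitary. Let $T=\Psi(L)$ be the torus of
unramified characters. Each $x\in T$ is the product of a unitary character $x_u$
and a positive character $|x|$. Let $W$ be the group of all maps
\[T\to T,\quad\chi\mapsto\chi_w\,w(\chi),\qquad
w\in N_G(L)/L,\quad w\sigma\cong\sigma\otimes\chi_w.\]
The translations in $W$ form a normal subgroup $\cG$, with $T/\cG=D$ and
$W/\cG=W_\fs$. We put $X=T/W$. Let $K$ be a small open normal subgroup of a
special maximal compact subgroup $K_0$, such that $\cH_K=e_K\cH^\fs(G)e_K$ is
Morita equivalent to $\cH^\fs(G)$ \cite{B}. We identify representations with
their $K$-invariants.

Consider the pairs $(M,\delta)$, with $M$ a Levi subgroup and $\delta$ in its
discrete series, whose induced representations belong to $\fs$. Up to conjugacy
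and twist there are finitely many \cite{Wa}. Choose representatives such that
$M\supset L$ and $\delta$ has cuspidal support $\sigma\otimes x_\delta\nu_\delta$,
with $x_\delta$ unitary and $\nu_\delta$ positive. One of them is the
\emph{principal} pair $(L,\sigma)$. For each pair put $Y=\Psi(M)$, define
$\Gamma$ from $(M,\delta)$ as $W$ was defined from $(L,\sigma)$, and consider
the closed embedding
\[\iota:Y\to T,\qquad\iota(y)=x_\delta\cdot y|_L.\]
Let $W_\iota\subset W$ be the pointwise stabilizer of $\iota(Y)$. Let
$\gamma\in\Gamma$. Comparing cuspidal supports and using the irreducibility of
$Y$, we find $w_\gamma\in W$ with
$w_\gamma(\nu_\delta\iota(y))=\nu_\delta\iota(\gamma y)$ for all $y$. Taking
absolute values, we see that the linear part of $w_\gamma$ fixes $\nu_\delta$.
Hence $w_\gamma\iota=\iota\gamma$.

We use the normalized intertwining operators $R_{P'|P}(\delta\otimes y)$ of
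\cite[Theorem 2.1]{Ar}. Their construction needs only properties of
$\mu$-functions which hold in every characteristic \cite{Wa}. They are rational
in $y$, multiplicative, unitary for unitary $y$, and compatible with conjugation
and induction. If $P$ and $P'$ are adjacent across the root $\alpha$, the
operator and its inverse are regular outside finitely many hypersurfaces. On
each of these, $\langle\log|y|,\alpha^\vee\rangle$ is a nonzero constant.

Let $U_P\subset Y$ be the complement of those hypersurfaces on which this
constant is negative, for the roots $\alpha$ of $P$. It contains every $y$ such
that $|y|$ is $P$-dominant. On $U_P\cap U_{P'}$ the operator $R_{P'|P}$ is
regular and invertible. So the families $I_P^G(\delta\otimes y)$ on the sets
$U_P$ glue to a vector bundle $\cE_\delta$ on $Y$, with an action of $\cH_K$.
Transport of structure by elements of $K_0$ makes it a $\Gamma$-bundle. Put
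\[\cJ=\bigoplus_{(M,\delta)}\End(\cE_\delta)^\Gamma .\]
The idea of imposing regularity on the dominant side is that of \cite{BK}. We
make $\cJ$ a $k$-algebra by means of the maps $\iota:Y/\Gamma\to X$.

\begin{prop}\label{asym}
The bundles $\cE_\delta$ are of Knapp--Stein type. The simple $\cJ$-modules
restrict to the standard modules in $\fs$, each occurring once. We have
\[\cH^\fs(G)\asymp\cJ,\]
and the tempered representations correspond to the simple $\cJ$-modules with
unitary central character.
\end{prop}
\begin{proof}
Given $y$, let $Q$ be the parabolic subgroup for which $|y|$ is strictly
dominant, and let $M'\supset M$ be its Levi factor. Then
\[\cE_{\delta,y}=I_Q^G\big(I^{M'}(\delta\otimes y_u)\otimes|y|\big).\]
The group $\Gamma_y$ is the stabilizer of $\delta\otimes y_u$ in $N_{M'}(M)/M$,
and it acts by normalized self-intertwining operators. By the theorems of
Harish-Chandra and Knapp--Stein \cite{Si}, it is the semidirect product of a
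Weyl group acting by scalars and an $R$-group, whose operators form a basis of
the commuting algebra of $I^{M'}(\delta\otimes y_u)$. So $\cE_\delta$ is of
Knapp--Stein type, and $\pi_{y,\rho}=I_Q^G(\tau_\rho\otimes|y|)$ with
$\tau_\rho$ irreducible and tempered. An irreducible tempered representation
determines its discrete series support up to conjugacy \cite[III.4.1]{Wa}. Hence
each standard module occurs once.

A standard module contains its Langlands quotient once, and its other factors
have Langlands exponents of smaller norm \cite[XI.2]{BW}. So $\cH_K\to\cJ$ is
triangular when $k$ acts on $\cJ$ through the maps $\nu_\delta\iota$. The point
$\nu_\delta$ lies in the largest subtorus of $T$ fixed by the linear parts of
the $w_\gamma$. For every $\nu$ in this subtorus, $\nu\iota$ induces a finite
map $Y/\Gamma\to X$. Write $\nu_\delta$ as a product of values of cocharacters
of the subtorus. Then finitely many deformations of the central character
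replace $\nu_\delta$ by $1$. Finally, the Langlands quotient of $\pi_{y,\rho}$
is tempered if and only if $\iota(y)$ is unitary.
\end{proof}

\section{The crossed product}

We state the results of Solleveld that we need. He works with right modules, so
we pass to opposite algebras. Let $\ft$ be the Lie algebra of $T$, and let
$\Pi=I_P^G(\sigma\otimes\cO(T))$.

\medskip
(S1) \cite[Theorem A]{So1}. There is a cocycle $\natural:W^2\to\CC^\times$ with
\[\End_G(\Pi)\otimes_{\cO(T)}\CC(T)\cong\CC(T)\rtimes\CC[W,\natural^{-1}].\]
We put
\[A=A_\fs=\cO(T)\rtimes\CC[W,\natural].\]
Let $\Gr(A)$ be the Grothendieck group of finite-dimensional $A$-modules. By
Clifford theory, its part over $Wx$ is the Grothendieck group of
$\CC[W_x,\natural]$.

(S2) \cite[Theorems B, C]{So1}. Let $x$ be unitary, with Knapp--Stein
decomposition $W_x=W_x^\circ\rtimes R_x$. There is a twisted graded Hecke algebra
\[\HH_x=\HH_x^\circ\rtimes\CC[R_x,\natural]=\cO(\ft)\otimes\CC[W_x,\natural],\]
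in which $\cO(\ft)^{W_x^\circ}$ is central in $\HH_x^\circ$. There is an
equivalence $\cF_x$ from the finite length representations whose cuspidal
supports have unitary part in $Wx$, to the finite-dimensional $\HH_x$-modules
with real weights. It commutes with parabolic induction and preserves
temperedness. It respects the centres, via $\xi\mapsto x\exp\xi$.

(S3) \cite[Theorem 2.5]{So2}. There is an isomorphism $\zeta$ from the
Grothendieck group of finite length representations in $\fs$ to $\Gr(A)$. For
tempered $\pi$ in the domain of $\cF_x$, the class $\zeta(\pi)$ lies over $Wx$
and is the restriction of $\cF_x(\pi)$ to $\CC[W_x,\natural]$. For a tempered
representation $\tau$ of a Levi subgroup $M'\supset L$, and $\chi\in\Psi(M')$,
we have
$\zeta(I_Q^G(\tau\otimes\chi))=\Ind(\zeta^{M'}(\tau)\otimes\chi)$.

(S4) Restriction from the irreducible tempered $\HH_x$-modules with real weights
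to $\CC[W_x,\natural]$ has a unipotent triangular matrix. This is
\cite[Theorem 6.2]{So3}, stated with cocycles in \cite{So4}. Its hypothesis on
parameters in type $F_4$ holds for all $p$-adic groups by
\cite[Theorem F]{So5}.
\medskip

The divisors on $T$ form a permutation module, and ${\rm Pic}\,T=0$. Therefore
\begin{equation}\label{H2}
H^2(W,\cO(T)^\times)\to H^2(W,\CC(T)^\times)\quad\text{is injective.}
\end{equation}
By (S1) and \eqref{H2} we may multiply the operators on the principal bundle
$\cE_\sigma$ by units so that their cocycle is $\natural^{-1}$. This does not
change $\cJ$.

For a simple $\cJ$-module $\pi$, let $\theta(\pi)$ be the image under $\zeta$ of
the corresponding standard module.

\begin{lem}\label{theta}
Over each point $Wx$, the matrix of $\theta$ is nonnegative and triangular. It
maps the simple modules of the principal summand bijectively onto the classes
$\Ind_{R_x}^{W_x}\rho$, for $\rho\in\Irr\,\CC[R_x,\natural]$.
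\end{lem}
\begin{proof}
Let $M'$ be the Levi subgroup which centralizes $|x|$. The simple $\cJ$-modules
over $Wx$ are the $I_Q^G(\tau\otimes|x|)$, with $\tau$ irreducible and tempered
in the domain of $\cF^{M'}_{x_u}$. Also $W_x=W^{M'}_{x_u}$. By (S3) we may
therefore assume that $M'=G$ and $x$ is unitary. The first statement is then
(S4). By (S2), the semisimple representation $I_P^G(\sigma\otimes x)$
corresponds to
\[\Ind_{\cO(\ft)}^{\HH_x}\CC_0=\bigoplus_\rho
\big(\Ind_{\cO(\ft)\rtimes R_x}^{\HH_x}\rho\big)^{\dim\rho}.\]
Its commuting algebra has dimension $|R_x|=\sum(\dim\rho)^2$. So the summands
are irreducible and distinct, and their restrictions are as stated.
\end{proof}

The map $\theta$ exists only on Grothendieck groups. We now realize it, up to an
error that we can control, by a bimodule.

Let $\cO(\cZ)$ be the ring of families $(f_w)_{w\in W}$ in $\cO(T)$ such that
$f_w=f_{ws}$ on every hypersurface fixed pointwise by an element $s$. This is a
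ring of the kind introduced in \cite{GKM}. The variety $\cZ$ is glued from
$W\times T$, and $W\times W$ acts by $(a,b)(w,t)=(awb^{-1},bt)$. It has two maps
to $T$, the \emph{left} map $wt$ and the \emph{right} map $t$.

Let $W'_x\subset W_x$ be the subgroup generated by all reflections. Complete at
$x$ along the right map. Then $\cO(\cZ)$ becomes a product, indexed by $W/W'_x$,
of copies of $\hat\cO_x\otimes_{\hat\cO_x^{W'_x}}\hat\cO_x$. Indeed both sides
are reflexive $\hat\cO_x$-modules, and they agree in codimension one. So the
right map is finite and flat.

Fix $(M,\delta)$ and put $\cZ_Y=(\cZ\times_TY)/W_\iota$, formed with the right
map and the second copy of $W$. This scheme is finite and flat over $Y$, and
$W\times\Gamma$ acts on it. The left map sends it to $T$, compatibly with the
maps to $X$. Its points over $y$ form the set
\[\Omega_y=W/W'_{\iota(y)}W_\iota .\]
Let $\Lambda$ be the crossed product of $\cO(\cZ_Y)$ by $W\times\Gamma$, twisted
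by $\natural$ and by the cocycle of $\cE_\delta$. From now on, equivariant
objects carry these cocycles. A finitely generated $\Lambda$-module $\cN$ is an
equivariant sheaf on $Y$ with a commuting action of $A$. We define
\[[\cN]_y=\sum_i(-1)^i\,{\rm Tor}_i^{\cO(Y)}(\cN,\CC_y),\qquad
\Theta_y=\sum_\rho\theta(\pi_{y,\rho})\otimes\rho .\]
Both lie in $\Gr(A)\otimes\Gr(\Gamma_y)$. In the second, $\Gamma_y$ acts on
$\rho$ as it does in $\cE_{\delta,y}$.

\begin{lem}\label{real}
There are integers $c>0$, $n\ge0$ and a finitely generated $\Lambda$-module
$\cN$, projective over $\cO(Y)$, such that $[\cN]=c\,\Theta+n[\Lambda]$.
\end{lem}
\begin{proof}
Consider systems $(\vartheta_y)_{y\in Y}$ of complex linear combinations of such
classes. Let $\vartheta_y(\gamma)\in\Gr(A)\otimes\CC$ be obtained by taking the
trace of $\gamma\in\Gamma_y$. We impose three conditions.
\begin{enumerate}
\item[(a)] The system is $\Gamma$-invariant.
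\item[(b)] Let $Y'$ be a component of $Y^\gamma$, and let $H$ be the pointwise
stabilizer of $\iota(Y')$. On $Y'$, the function $\vartheta_y(\gamma)$ is a
combination, with constant coefficients, of the families
$\Ind_H^W(\iota(y)\otimes\varrho)$, $\varrho\in\Irr\,\CC[H,\natural]$.
\item[(c)] For unitary $y$, the class $\vartheta_y$ is a combination of classes
of $W\times\Gamma_y$-equivariant vector bundles on the finite set $\Omega_y$.
\end{enumerate}
Every algebraic family of $A$-modules on $Y'$ with central character $\iota$ has
the form in (b). For its multiplicities are constant on a dense open set, and
traces are continuous.

\emph{Step 1: the systems $[\cN]$ satisfy} (a)--(c). Conditions (a) and (c) are
clear. If $\cN$ is projective over $\cO(Y)$, we obtain (b) from the eigenbundles
of $\gamma$ on $Y'$. In general, take a free resolution over $\Lambda$. Since
$\Lambda$ is projective over $\cO(Y)$, so are all syzygies from degree $\dim Y$
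on.

\emph{Step 2: $\Theta$ satisfies} (a)--(c). Condition (a) is clear. For (b),
write $Y'=y_0\Psi(M')$ with $y_0$ unitary, where $M'$ is the Levi subgroup with
$\fa_{M'}=\fa_M^\gamma$. For $y=y_0\chi$ and suitable $Q$ we have
$\cE_{\delta,y}=I_Q^G(I^{M'}(\delta\otimes y_0)\otimes\chi)$. On this space
$\gamma$ is induced from a fixed endomorphism of $I^{M'}(\delta\otimes y_0)$. So
$\Theta_y(\gamma)=\zeta(I_Q^G(\tau\otimes\chi))$ for a fixed complex combination
$\tau$ of tempered representations, and (b) follows from (S3).

For (c), put $x=\iota(y)$ and
\[E=\varprojlim\,\cF_x(\cE_\delta/\fm_y^j\cE_\delta).\]
This is a free $\hat\cO_y$-module with an action of $\HH_x$ and a commuting
semilinear action of $\Gamma_y$. By (S2) it is induced from a module $E^M$ over
the corresponding algebra for $M$, whose finite group is $W_\iota$. Hence
\[E=\bigoplus_{r\in W_x/W_x^\circ W_\iota}E_r,\qquad
E_r=\HH_x^\circ\,r\otimes E^M,\]
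and $W_x$ permutes the summands by left multiplication.

Over the fraction field of $\hat\cO_y$, the weights of $\cO(\ft)^{W_x^\circ}$ on
$E_r$ are of the form $W_x^\circ\,r(\lambda+\xi)$. Here
$\lambda\in W_\iota\log\nu_\delta$ is constant, and $\xi$ is the generic formal
point of $\fa_{M,\CC}^*$. The linear part $\xi\mapsto r\xi$, taken modulo
$W_x^\circ$, determines the coset of $r$. So each $E_r$ is singled out by its
weights. An element $\gamma\in\Gamma_y$ commutes with $\HH_x$ and replaces $\xi$
by $w_\gamma^{-1}\xi$. It therefore maps $E_r$ to $E_{rw_\gamma^{-1}}$. By (S3),
$E/\fm_yE$ represents $\Theta_y$, and it is an equivariant bundle on
$W_x/W_x^\circ W_\iota$. Since $W_x^\circ\subset W_x'$, this proves (c).

\emph{Step 3: a system $\vartheta$ with} (a)--(c) \emph{is a complex combination
of systems $[\cN]$.} Choose $Y'$ of maximal dimension such that, for some
$\gamma$, it is a component of $Y^\gamma$ on which $\vartheta(\gamma)$ is not
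identically zero. Let $\Gamma'$ be its pointwise stabilizer, and let $y\in Y'$
be a general unitary point. Put $d(\gamma)=\det(1-\gamma)$, computed on the
conormal space of $Y'$. By maximality, $\vartheta_y(\gamma)=0$ whenever
$d(\gamma)=0$. The combinations in (c) are stable under multiplication by class
functions on $\Gamma'$. So $\vartheta_y=d\cdot\sum c_j[V_j]$ for some
equivariant bundles $V_j$ on $\Omega_y$.

The natural map $\Omega_y\times Y'\to\cZ_Y$ makes
\[\cN_j=\Ind_{\Gamma'}^\Gamma\big(V_j\otimes\cO(Y')\big)\]
a $\Lambda$-module. By the Koszul complex, $V_j\otimes\cO(Y')$ has class
$d\cdot[V_j]$ along $Y'$. By (a) and (b), the system $\sum c_j[\cN_j]$ equals a
fixed positive multiple of $\vartheta$ at the general points of $Y'$. It
vanishes off $\Gamma Y'$. We subtract it with the appropriate factor. By (b),
this removes the translates of $Y'$ from the finite list of components on which
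$\vartheta$ is nonzero, and it adds only components of smaller dimension. The
claim follows by induction.

\emph{Step 4.} The systems $\Theta$ and $[\cN]$ have integer coefficients. So
Step 3 gives $c\,\Theta=[\cN^+]-[\cN^-]$ with $c$ a positive integer. Let $\cN$
be the direct sum of a high even syzygy of $\cN^+$, a high odd syzygy of
$\cN^-$, and a free module of large rank.
\end{proof}

\begin{thm}\label{main}
For every connected reductive group $G$ over $F$ and every $\fs$, we have
\[\cH^\fs(G)\asymp\cO(T)\rtimes\CC[W,\natural].\]
The resulting bijection takes the tempered representations onto the simple
modules with unitary central character.
\end{thm}
\begin{proof}
By Proposition~\ref{asym} it suffices to prove that $A\approx\cJ$. We construct
an $A$-$\cJ$-bimodule $\cP$, one summand at a time, by means of Lemma~\ref{KS}.

For the principal pair take $\Hom(\cE_\sigma,A)^W$, where right multiplication
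makes $A$ a $W$-bundle with cocycle $\natural^{-1}$. It sends $\pi_{x,\rho}$ to
$\Ind_{R_x}^{W_x}\rho^*$. By Lemma~\ref{theta}, these are the classes
$\theta(\pi_{x,\rho})$ up to a permutation. The class $\reg_x$ of the regular
representation of $\CC[W_x,\natural]$ is a positive combination of them.

For each other pair take $\Hom(\cE_\delta,\cN)^\Gamma$, with $\cN$ as in
Lemma~\ref{real}. The $A$-module $\Hom_{R_y}(\rho,\Lambda_y)$ is induced from
$\cO(T)$, so its class is a multiple of $\reg_{\iota(y)}$. Hence this summand
sends a simple module $\pi$ over $Wx$ to
\[c\,\theta(\pi)+n_\pi\reg_x,\qquad n_\pi\ge0.\]

It follows that the multiplicity matrix of $\cP$ is a product $m_x=\theta'u$.
Here $\theta'$ is $\theta$ with its columns permuted and rescaled, and $u$ adds
nonnegative combinations of principal simple modules to the other ones. Both
matrices are nonnegative and triangular. The difference $m_x-\theta'$ is the
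multiplicity matrix of the bimodule $\bigoplus\Hom(\cE_\delta,\Lambda^n)^\Gamma$,
summed over the non-principal pairs. So by spreading out, the factorization
holds Galois equivariantly at every prime. Thus every $m_\fp$ is admissible.

The projective $\cJ$-module $\cP$ is a generator, because
$\cP\otimes_\cJ\pi\neq0$ for all simple $\pi$. So $\End_\cJ(\cP)$ is Morita
equivalent to $\cJ$. Apply Proposition~\ref{crit} to $A\to\End_\cJ(\cP)$.
\end{proof}

\section{The extended quotient}

In this section $W$ is any finite group of affine transformations of a torus
$T$, and $k=\cO(T)^W$. A \emph{flat} is a connected component $Y$ of the fixed
set of a subgroup. Let $N_Y$ be its stabilizer and $H_Y$ its pointwise
stabilizer.

\begin{defn}
The flat $Y$ is \emph{central} if there is an $N_Y$-stable root system in the
Lie algebra of $T$, whose Weyl group $H^\circ$ lies in $H_Y$, such that
$H_Y/H^\circ$ is central in $N_Y/H^\circ$.
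\end{defn}

\begin{thm}\label{ext}
If all flats are central, then $\cO(T)\rtimes W\approx\cO(T\q W)$.
\end{thm}

We need three lemmas. The first lets a family of modules descend along a finite
quotient, whatever its singularities. Its proof uses Fell's absorption property
of the regular representation.

\begin{lem}\label{transfer}
Let a finite group $\Gamma$ act on an affine variety $Y$. There is a finite type
$\cO(Y)^\Gamma$-algebra $C\supset\cO(Y)$ with exactly one simple module over
each orbit $\Gamma y$. The class of its restriction to $\cO(Y)$ is a positive
multiple of $\sum_{g\in\Gamma}[gy]$.
\end{lem}
\begin{proof}
We construct a $\Gamma$-module $V$, with an equivariant action of the algebra
$\CC^\Gamma$ of functions on $\Gamma$, and subalgebras $E_H$ as in
Lemma~\ref{jets}. Each $E_H$ will be a full matrix algebra containing
$(\CC^\Gamma)^H$. Then Lemma~\ref{jets}, with $n=1$, gives an algebra $C$ which
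contains $(\cO(Y)\otimes\CC^\Gamma)^\Gamma=\cO(Y)$ and has the stated
properties.

Start with $V=\CC^\Gamma$, and treat the conjugacy classes of subgroups in order
of decreasing size. Let $H$ be the next subgroup, $N$ its normalizer,
$j=[N:H]$ and $E=(\End V)^H$. The algebra $E$ contains $(\CC^\Gamma)^H$ and all
$E_{H'}$ with $H'\supsetneq H$. Let $U$ be the $E\rtimes(N/H)$-module induced
from the $E$-module $V$. As an $E$-module it is $V^j$. The $E\rtimes N$-modules
\[V\otimes\CC[\Gamma]^j\qquad\text{and}\qquad U\otimes\CC[\Gamma],\]
with $N$ acting diagonally, are induced from isomorphic $E$-modules. So they are
isomorphic. Replace $V$ by $V\otimes\CC[\Gamma]^j$, and the earlier algebras by
their tensor products with $1$. Put $E_H=\End U\otimes1$. It contains $E$, is
stable under $N$, and is fixed pointwise by $H$. Define the algebras for the
conjugates of $H$ by conjugation.
\end{proof}

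We call an equivariant matrix \emph{decomposable} if it is a product of
equivariant triangular matrices. Their off-diagonal entries may have either
sign.

\begin{lem}\label{thin}
Let $f:\QQ[S']\to\QQ[S]$ be decomposable, let $o\in S'$ be a fixed point, and
suppose that $\tau=f(o)>0$. Put $f_n(o)=\tau$ and $f_n(s)=f(s)+n\tau$ for
$s\ne o$. Then $f_n$ is admissible for all large $n$.
\end{lem}
\begin{proof}
We may assume that $|S|>1$, and identify $S'$ with $S$ so that $f$ is a product
of triangular matrices with $\beta=1$. Let $u_c$ be the matrix that adds $c\,o$
to each $s\neq o$, and let $l_c$ be its transpose. Then $f_n=fu_n$. If
$p^{-1}\tau>0$, then $p^{-1}f_n\ge0$ for large $n$. Call $p$ \emph{inner} if
$p>0$ and $p^{-1}\tau>0$. For $c$ large, and then $\varepsilon>0$ small, the
matrices
\[p_0=l_\varepsilon u_\varepsilon,\qquad p_1=fu_cl_{-\varepsilon}\]
are inner. The chains $1,l_\varepsilon,p_0$ and $p_1,fu_c,f_n$ meet the
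conditions of Definition~\ref{adm} for large $n$. It remains to join $p_0$ to
$p_1$ by a chain of inner matrices, independent of $n$.

Let $V_0$ be the space of invariants in $\RR[S]$, so that $\dim V_0\geq2$. We
regard $\GL(V_0)$ as a normal subgroup of the equivariant real matrices, acting
trivially on the other isotypic components. Join each triangular factor of
$p_0^{-1}p_1$ to $1$ by a segment. This gives a path $g_t$ from $p_0$ to $p_1$,
such that $g_t^{-1}g_{t'}$ is triangular whenever $t$ and $t'$ lie on the same
segment.

Let $v_t$ be a path of positive invariant vectors from $p_0^{-1}\tau$ to
$p_1^{-1}\tau$. The fibration $\GL^+(V_0)\to V_0\setminus0$ has connected
fibres. So there is a loop $z_t$ at $1$ in $\GL^+(V_0)$ with
$g_tz_tv_t=\tau$. Let $\mathbf 1$ be the row of ones. For $\lambda\ge0$, the
matrix
\[g_tz_t+\lambda\,\tau\mathbf 1=g_tz_t(1+\lambda\,v_t\mathbf 1)\]
sends a positive multiple of $v_t$ to $\tau$, and its last factor lies in
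$\GL^+(V_0)$. For large $\lambda$ it is inner for all $t$. For $t=0,1$ it is
inner for all $\lambda\geq0$. So after enlarging the parameter interval we have
a path $g_tz_t$ of inner matrices from $p_0$ to $p_1$, with
$z_t\in\GL^+(V_0)$.

Being inner is an open condition. Subdivide finely at rational $t$, and
approximate the $z_t$ by rational matrices. Each step is then the product of a
triangular matrix near $1$ and a rational element of $\GL(V_0)$ near $1$. By
Gaussian elimination in the basis of orbit sums, the latter is a product of
boundedly many elementary matrices near $1$ and a rescaling of $o$ near $1$. All
of these are triangular on $\QQ[S]$. Finally, a triangular matrix $h$ near $1$
equals $(hb)b^{-1}$, where $b=1+\epsilon e$, the matrix $e$ is the incidence
matrix of the strict order, and $\epsilon$ is twice the largest absolute value
of an entry of $h-1$. Both $b$ and $hb$ are nonnegative, triangular and near
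$1$. This gives the required chain.
\end{proof}

Let $a$ generate a normal basis of the field of $|W|$-th roots of unity over
$\QQ$, with $\Tr\,a=1$. For a subgroup $H\subset W$, define a rational version
of its character table:
\[f_H:\QQ[\Conj(H)]\to\QQ[\Irr(H)],\qquad
f_H(\gamma)=\sum_{\pi}\Tr\big(a\,\chi_\pi(\gamma)\big)\,\pi .\]
It is the product of the character table and the operator $\sum_ja^{(j)}P_j$,
where the $a^{(j)}$ are the conjugates of $a$ and $P_j(\gamma)=\gamma^j$. By the
normal basis property it is invertible. We have $f_H(1)=\reg_H$. By Frobenius
reciprocity, $\Ind_{H'}^Hf_{H'}(\gamma)=f_H(\gamma)$ for $\gamma\in H'\subset H$.

\begin{lem}\label{table}
If $Y$ is central and $H=H_Y$, then $f_H$ is decomposable for the group $N_Y$.
\end{lem}
\begin{proof}
We use three remarks. For a trivial action, every invertible matrix of size at
least $2$ is decomposable. A tensor product of decomposable matrices is
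decomposable, even if the group permutes the factors: use the product order. A
decomposable matrix induces a decomposable matrix on the sets of orbits of a
normal subgroup.

Write $N_Y=H^\circ\rtimes N^+$ and $H=H^\circ\rtimes R$, where $N^+$ preserves a
chamber and $R$ is central in $N^+$. Let $H_1$ be an irreducible factor of
$H^\circ$, with group $\Aut$ of diagram automorphisms. Each irreducible
character of $H_1$ extends to its stabilizer in $H_1\rtimes\Aut$, because the
subgroups of $S_3$ have trivial Schur multiplier. The extension is rational,
since this stabilizer is $H_1$, $H_1\times\{\pm1\}$, $W(B_n)$ or $W(F_4)$.
Choose the extensions $\Aut$-equivariantly. By permuting tensor factors, they
give equivariant rational extensions $\tilde\pi$ of all $\pi\in\Irr(H^\circ)$.

For $r\in R$ consider the invertible table $(\tilde\pi(c))$, where $c$ runs over
the $H^\circ$-classes in $H^\circ r$, and $\pi$ over the $r$-stable characters.
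We claim that it is decomposable for $N^+$. It is the tensor product, over the
cycles of $r$ on the irreducible factors, of the analogous tables for pairs
$(H_1,r_1)$. The stabilizer of a cycle acts through the centralizer of $r_1$ in
$\Aut$. This action on the rows and columns is trivial, unless $r_1=1$ and $H_1$
has type $D_{2m}$. In that case the classes and the characters form isomorphic
$\Aut$-sets. Each has at least two fixed points and $d\ge2$ isomorphic
nontrivial orbits, of size $3$ for $D_4$ and of size $2$ otherwise. The group of
equivariant matrices is $\GL(V_0)\times\GL_d(\QQ)$, where $V_0$ is the space of
rational invariants. The decomposable matrices contain the first factor and
project onto the second, so they exhaust this group. This proves the claim.

The irreducible characters of $H$ are the $\Ind(\tilde\pi\otimes\rho)$, with
$\pi\in\Irr(H^\circ)/R$ and $\rho$ a character of the stabilizer $R_\pi$. The
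value of such a character on $c\subset H^\circ r$ is
$\rho(r)\sum_{\pi'\in R\pi}\tilde\pi'(c)$ if $r\in R_\pi$, and zero otherwise.
So $f_H$ is a composition
\[\QQ[\Conj(H)]\to\QQ[\{(R\pi,r):r\in R_\pi\}]\to\QQ[\{(R\pi,\rho)\}].\]
The first map is induced on $R$-orbits by the above tables. The second is given,
for each $R\pi$, by the invertible matrix $f_{R_\pi}$, which is $1$ if $R_\pi$
is trivial. Since $R$ is central, $N^+$ acts on these pairs only through $R\pi$.
Hence both maps are decomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ext}]
Put $A=\cO(T)\rtimes W$. The components of $T\q W$ are the varieties
$Y'/\Gamma'$. Here $(\gamma,Y')$ runs, up to conjugacy, over the pairs with $Y'$
a component of $T^\gamma$, and $\Gamma'$ is the stabilizer of the pair. Put
$H'=H_{Y'}$. For large $n$, let $\varsigma$ be a representation of $H'$ whose
class is a positive multiple of
\[f_{H'}(\gamma)+n\,\reg_{H'}\quad(\gamma\ne1),\qquad\reg_{H'}\quad(\gamma=1).\]
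This class is $\Gamma'$-invariant. The family $\Ind_{H'}^W(y\otimes\varsigma)$
and Lemma~\ref{transfer} give homomorphisms
\[A\to M_d(\cO(Y'))\to M_d(C)\leftarrow\cO(Y'/\Gamma'),\]
and the last one is triangular. Let $B$ be the direct sum of the algebras
$M_d(C)$. Then $B\approx\cO(T\q W)$.

Let $\fp$ be a prime of $k$. Choose an irreducible subvariety of $T$ over
$V(\fp)$, let $H$ be its generic isotropy group, and let $Y$ be the component of
$T^H$ containing it. Then $S_\fp(A)=\Irr(H)$ and $S_\fp(B)=\Conj(H)$, and the
Galois group acts through a subgroup of $N_Y/H$. Up to positive rescaling of the
columns, the matrix $m_\fp$ of $A\to B$ is the matrix $f_n$ of
Lemma~\ref{thin}, for $f=f_H$ and $o=1$. There are finitely many flats. So by
Lemmas~\ref{thin} and~\ref{table}, one value of $n$ makes every $m_\fp$
admissible. Now apply Proposition~\ref{crit}.
\end{proof}

\section{The Iwahori ideal, $\SL(n)$ and the classical groups}

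We return to the notation of section 5. The following argument is standard.

\begin{lem}\label{triv}
Suppose that $G$ is quasi-split and $\sigma$ is generic, or that $\sigma$ is the
trivial representation of a minimal Levi subgroup. Then $A_\fs$ is Morita
equivalent to $\cO(D)\rtimes W_\fs$.
\end{lem}
\begin{proof}
In the first case take the Whittaker coinvariants of $\Pi\otimes_{\cO(T)}\CC(T)$
for a suitable nondegenerate character \cite{Ro}. In the second case take the
$K_0$-invariants. We obtain a one-dimensional $\CC(T)$-space on which the
algebra of (S1) acts. So $\natural$ is a coboundary in $\CC(T)^\times$, and
\eqref{H2} gives $A_\fs\cong\cO(T)\rtimes W$. Finally, $\cG$ acts freely on $T$.
\end{proof}

\begin{thm}\label{cases}
Parts {\rm(1)} and {\rm(2)} of the conjecture hold for
\begin{enumerate}
\item[\rm(a)] the Iwahori ideal of every connected reductive group;
\item[\rm(b)] every Bernstein ideal of $\SL(n,F)$;
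\item[\rm(c)] every Bernstein ideal of a symplectic or special orthogonal group.
\end{enumerate}
\end{thm}
\begin{proof}
In each case $A_\fs$ is Morita equivalent to $\cO(D)\rtimes W_\fs$. For (a) and
(b) this is Lemma~\ref{triv}. For (c) the cocycle is trivial by \cite{He}, see
the introduction to \cite{So1}. By Theorems~\ref{main} and~\ref{ext} it remains
to show that all flats $Y\subset D$ are central. Part (2) then follows, since
$\approx$ preserves central characters.

(a) The group $W_\fs$ acts on the character lattice of $D$ as a reflection
group. So it is the Weyl group of a complex reductive group with maximal torus
$D$. Pass to a finite central cover with simply connected derived group, and let
$\tilde D\to D$ be the resulting isogeny, with kernel $Z$. For $\tilde y$ over
$Y$, the homomorphism
\[H_Y\to Z,\qquad h\mapsto h(\tilde y)\,\tilde y^{-1}\]
is independent of $\tilde y$, because $Y$ is connected and $Z$ is finite and
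fixed by $W_\fs$. It is therefore invariant under conjugation by $N_Y$. By
Steinberg's connectedness theorem \cite{St}, its kernel is the Weyl group of the
roots which are trivial on $Y$. So $Y$ is central.

(b) A point $\sigma'\in Y$ is contained in a supercuspidal representation
$\tilde\sigma'$ of the corresponding Levi subgroup of $\GL(n,F)$. For $h\in H_Y$
we have $h\tilde\sigma'\cong\tilde\sigma'\otimes(\omega_h\circ\det)$, with
$\omega_h$ unique modulo the self-twists of $\tilde\sigma'$. We can move
$\sigma'$ along $Y$ by twisting $\tilde\sigma'$ with $H_Y$-invariant unramified
characters. So the homomorphism $h\mapsto\omega_h$ is independent of $\sigma'$,
and hence invariant under $N_Y$. Take $\sigma'$ general. The stabilizer of
$\tilde\sigma'$ is a product of symmetric groups, namely the Weyl group of the
roots whose $\mu$-function vanishes at $\tilde\sigma'$. These $\mu$-functions
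also vanish at $\sigma'$, so the reflections fix $\sigma'$ \cite[5.4.2]{Si}. The
kernel of $h\mapsto\omega_h$ is therefore this Weyl group, and $Y$ is central.

(c) With a suitable base point, $D=\prod(\CC^\times)^{e_i}$ and
$\prod W_i'\subset W_\fs\subset\prod W_i$ \cite{He}. Here $(W_i',W_i)$ is
$(S_{e_i},S_{e_i})$ or $(W(D_{e_i}),W(B_{e_i}))$, acting by permutations and
inversions of the coordinates. In a factor of the second kind, the coordinates
equal to $1$ on $Y$ form a \emph{block}, and so do those equal to $-1$. Let
$H^\circ\subset H_Y$ be generated by the reflections
$t_a\leftrightarrow t_b^{\pm1}$, $a\ne b$, which fix $Y$ pointwise. An element
of $H_Y/H^\circ$ is determined by the parity of the number of its inversions in
each block. The group $N_Y$ preserves every block, so $Y$ is central.
\end{proof}

\section{A counterexample}

Let the residue characteristic of $F$ be odd. Let $\epsilon$ be the unramified
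quadratic character of $F^\times$, and let $\eta$ be a ramified one. Choose
unitary supercuspidal representations $\tau_1$, $\tau_2$ of $\GL(2,F)$ whose
groups of self-twists are $\{1,\eta\}$ and $\{1,\epsilon\eta\}$. They arise from
the two ramified quadratic extensions, and from characters $\psi$ of these such
that $\psi/\bar\psi$ has order greater than $2$. With $\nu$ the spinor norm,
consider the connected split group
\[G=\{(g,h_1,h_2)\in{\rm GSpin}(8)\times\GL(2)\times\GL(2):
\nu(g)\det h_1\det h_2=1\}.\]
Let $L=G\cap(T_0\times\GL(2)\times\GL(2))$, where $T_0$ is a split maximal torus
of ${\rm GSpin}(8)$.

A character of $T_0$ is a tuple $(\chi_1,\dots,\chi_4;\chi_0)$ of characters of
$F^\times$. The Weyl group permutes $\chi_1,\dots,\chi_4$, and replaces an even
number of the $\chi_i$ by $\chi_0\chi_i^{-1}$. The character $\nu$ of $T_0$ has
a section. So the supercuspidal representations of $L$ are the tuples
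$(\chi_1,\dots,\chi_4;\chi_0;\pi_1,\pi_2)$, modulo simultaneous twisting by
$(\omega,\omega,\omega,\omega;\omega^2;\omega,\omega)$. We put
\[\sigma=(1,1,\eta,\eta;1;\tau_1,\tau_2),\qquad\fs=[L,\sigma]_G.\]

\begin{thm}\label{counter}
For this $G$ and $\fs$ we have $\cH^\fs(G)\asymp\cO(D)\rtimes W_\fs$, but
$\cH^\fs(G)$ is not geometrically equivalent to $\cO(D\q W_\fs)$.
\end{thm}
\begin{proof}
The representation $\sigma$ is generic. So the first statement follows from
Theorem~\ref{main} and Lemma~\ref{triv}.

\emph{Step 1: the torus.} Normalize the unramified twists of $\sigma$ by
$\chi_0=1$. Then $D$ is the quotient of
$\tilde D=\{(t_1,\dots,t_4;z_1,z_2)\}=(\CC^\times)^6$ by the map $e$ which
negates all six coordinates. Let $W_0\subset W(B_2)\times W(B_2)$ consist of the
elements with an even number of inversions, acting on $(t_1,t_2)$ and
$(t_3,t_4)$. The group $W_\fs$ is generated by $W_0$ and the permutation
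$(13)(24)$. The latter has to be followed by a twist with $\omega=\eta$. Since
$\eta\tau_1\cong\tau_1$ and $\eta\tau_2\cong\epsilon\tau_2$, it acts as
\[h(t_1,t_2,t_3,t_4;z_1,z_2)=(t_3,t_4,t_1,t_2;z_1,-z_2).\]
As $e$ acts freely, we may replace $(D,W_\fs)$ by $(\tilde D,\tilde W)$, where
$\tilde W=\langle W_0,e,h\rangle$. The Klein group $V=\tilde W/W_0$ is the
Galois group of the covering $(z_1,z_2)\mapsto(u_1,u_2)=(z_1^2,z_2^2)$. The
functions $u_1$, $u_2$ are units of $k$. Put $\KK=\CC(u_1,u_2)$.

\emph{Step 2: an invariant.} The Grothendieck group $K_0({\rm Var}_\KK)$ is
presented by the smooth projective varieties and the blow-up relations
\cite{Bi}. Hence there is a homomorphism $K_0({\rm Var}_\KK)\to\mathbb Z$ which
sends a smooth projective variety to the number of its components whose field of
constants has degree $4$ over $\KK$. It is a crude form of the measure of Larsen
and Lunts \cite{LL}, and it is invariant under the automorphisms of $\KK$.

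Let $B$ be a finite type $k$-algebra, not necessarily unital. Then $\Irr(B)$ is
a finite disjoint union of varieties, each open in the spectrum of the centre of
a prime quotient of $B$, cf.\ \cite{KNS}. Up to refinement, these do not depend
on the $k$-structure. They map to $(\CC^\times)^2$ by $(u_1,u_2)$. Let $\mu(B)$
be the value of the above homomorphism on the sum of the generic fibres.

A morphism which preserves the spectrum with respect to filtrations has
triangular multiplicity matrices. By spreading out, it induces a piecewise
isomorphism of spectra over $X$. So does a Morita equivalence. A run of Morita
equivalences through algebras not of finite type can be composed into a single
one. So the first two moves preserve $\mu$.

In the third move, $u_i$ becomes a unit in the centre of $B[t,t^{-1}]$. On each
indecomposable summand of $B$, and modulo nilpotents, such a unit is a power of
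$t$ times a central unit of $B$. So changing $t$ changes the map from the
spectrum of this summand to $(\CC^\times)^2$ by a translation. This does not
affect $\mu$. Hence $\mu$ is an invariant of geometric equivalence.

\emph{Step 3: the computation.} Let $Y\subset\tilde D$ be a flat, and let
$Y^\circ$ be its open part where the isotropy group is exactly $H=H_Y$. Over the
image of $Y^\circ$, the spectra of $\cO(\tilde D)\rtimes\tilde W$ and of
$\cO(\tilde D\q\tilde W)$ are
\[(Y^\circ\times\Irr(H))/N_Y\qquad\text{and}\qquad(Y^\circ\times\Conj(H))/N_Y.\]
If $Y$ is central, they are isomorphic by Lemma~\ref{table}.

All isotropy groups lie in $W_0$. Define blocks and $H^\circ$ as in the proof of
Theorem~\ref{cases}(c). There are four possible blocks, labelled by a factor
$W(B_2)$ and a sign, and $V$ permutes the labels simply transitively. The group
$H/H^\circ$ is the group of even subsets of the set of nonempty blocks. If at
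most two blocks are nonempty, this group has order at most $2$. If exactly three
are nonempty, $N_Y$ fixes the fourth label and hence all labels. In both cases
$Y$ is central.

There remains a single orbit of flats, that of
$Y=\{(1,-1,1,-1)\}\times(\CC^\times)^2$. Here $H$ is the group of even subsets
of the four labels, $N_Y/H=V$, and $Y/V$ is the torus with coordinates $u_1,u_2$.
The orbits of $V$ on $\Conj(H)=H$ have sizes
\[1,\ 1,\ 2,\ 2,\ 2.\]
The set $\Irr(H)$ consists of all subsets modulo complementation, and the orbits
on it have sizes
\[1,\ 1,\ 1,\ 1,\ 4.\]
This is Brauer's relation between the permutation representations of the Klein
group. We conclude that
\[\mu(\cO(D)\rtimes W_\fs)-\mu(\cO(D\q W_\fs))=1.\qedhere\]
\end{proof}

\section{Consequences}

\textsc{The smooth dual}. Theorem~\ref{main} shows that the parametrization of
each Bernstein component by a twisted extended quotient can be induced by an
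equivalence of algebras. In the cases of Theorem~\ref{cases}, the parameter
space can be taken to be the affine variety $D\q W_\fs$. The bijections depend
on the chosen chains of moves, and we do not claim that they are canonical.

\textsc{Homology}. Every move preserves periodic cyclic homology
\cite[\S5]{ABP}. So Theorem~\ref{main} explains the isomorphism
$HP_*(\cH^\fs(G))\cong HP_*(A_\fs)$, cf.\ \cite{So2}. By Theorem~\ref{counter},
geometric equivalence is a finer relation. In that example the crossed product
and the extended quotient have isomorphic periodic cyclic homology, and equally
many simple modules over every point of $X$.

\textsc{The commutative form}. By Theorem~\ref{main}, part (1) of the conjecture
holds for $\fs$ if and only if $A_\fs\asymp\cO(D\q W_\fs)$. This is a question
about a finite group, a torus and a cocycle. Theorem~\ref{ext} gives a
sufficient condition, and section 8 gives an obstruction. We have not found a
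condition which is both necessary and sufficient.

\end{document}
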